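\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hchi}{\widehat{\chi}}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\Li}{Li}

\begin{document}

\title[Kronecker coefficients and hypergraphs of random partitions]{Positivity of Kronecker coefficients and realizability of hypergraphs for random partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Christo and Michelen showed that three independent uniformly random partitions of $n$ are the marginals of a binary contingency table with probability at least $1-e^{-c\sqrt n}$. We prove that a bound of the same form holds for a stronger property, positivity of the Kronecker coefficient. This confirms a conjecture of Pak and Panova. The main step is deterministic: a Kronecker coefficient is positive whenever the largest hook lengths of its three partitions have product at most $cn^2$, which is optimal up to the constant. We also find the asymptotic value of a random Kronecker coefficient.

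For hypergraphs we determine the optimal exponent. A random partition of $3n$ fails to be the degree sequence of a $3$-uniform hypergraph with probability $\exp(-(\pi\sqrt2-\pi\sqrt{7/5}+o(1))\sqrt n)$.
\end{abstract}

\maketitle

\section{Introduction}

How often does the tensor product of two irreducible representations of $S_n$ contain a third? For $\la\vdash n$, write $\chi^\la$ for the irreducible character and $f^\la$ for its dimension. The multiplicity in question is the \emph{Kronecker coefficient}
$$g(\la,\mu,\nu)=\frac1{n!}\sum_{\sigma\in S_n}\chi^\la(\sigma)\chi^\mu(\sigma)\chi^\nu(\sigma).$$
Deciding whether it is positive is NP-hard \cite{IMW}. Nevertheless, Pak and Panova \cite[Conj.~8.2]{PP} conjectured that it is positive for almost all triples of partitions.

There is a combinatorial necessary condition. Let $T(\la,\mu,\nu)$ count the three-dimensional zero-one arrays, or \emph{binary contingency tables}, whose slices in the three directions have sums $\la$, $\mu$ and $\nu$. With primes denoting conjugate partitions, one has (see \cite[Section~2]{IMW})
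\begin{equation}\label{eq:gT}
g(\la',\mu',\nu')\le T(\la,\mu,\nu).
\end{equation}
Christo and Michelen \cite[Theorem~2]{CM} proved that $T(\la,\mu,\nu)>0$ with probability at least $1-e^{-c\sqrt n}$ for a uniformly random triple. They also showed that the known lower bound for $g$ by the number of pyramids is usually zero, so these bounds do not decide the conjecture. Our first theorem proves it.

\begin{theorem}\label{th:main}
There is $c>0$ such that independent uniformly random partitions $\la,\mu,\nu$ of $n$ satisfy
$$\P\big(g(\la,\mu,\nu)>0\big)\ge 1-e^{-c\sqrt n}.$$
\end{theorem}

Conjugation preserves the uniform measure, so by \eqref{eq:gT} this contains \cite[Theorem~2]{CM}. The order $\sqrt n$ in the exponent is optimal, because $g((n),\mu,\nu)=0$ when $\mu\neq\nu$. We do not determine the best $c$. We can, however, say how large the coefficient typically is.

\begin{theorem}\label{th:value}
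For independent uniformly random $\la,\mu,\nu\vdash n$, the ratio $n!\,g(\la,\mu,\nu)/(f^\la f^\mu f^\nu)$ converges in probability to $e^{6561/1000}$.
\end{theorem}

The other main result of Christo and Michelen \cite[Theorem~1]{CM} says that a random partition of $3n$ is the degree sequence of a $3$-uniform hypergraph with probability at least $1-e^{-c\sqrt n}$, for an unspecified $c>0$. Here we find the best exponent.

\begin{theorem}\label{th:hyper}
A uniformly random partition of $3n$ fails to be the degree sequence of a $3$-uniform hypergraph with probability
$$\exp\Big(-\big(\pi\sqrt2-\pi\sqrt{7/5}+o(1)\big)\sqrt n\Big).$$
\end{theorem}

The obvious obstruction $\la_1>n$ would give $\sqrt{4/3}$ in place of $\sqrt{7/5}$. It is exponentially more likely that one vertex has a large but admissible degree, while the other degrees leave no room for the graph formed by its edges.

\subsection{A deterministic criterion}

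Theorems \ref{th:main} and \ref{th:value} come from a result about all triples without very long rows or columns. Let $H(\la)=\la_1+\ell(\la)-1$ be the largest hook length of $\la$, and let $\hchi^\la=\chi^\la/f^\la$. For $\sigma\in S_n$, let $|\sigma|$ be $n$ minus the number of cycles of $\sigma$. Set
$$a_j=\sum_{|\sigma|=j}\hchi^\la(\sigma)\hchi^\mu(\sigma)\hchi^\nu(\sigma).$$
Thus $a_1$ is a sum over transpositions, and $a_2$ is a sum over $3$-cycles and double transpositions.

\begin{theorem}\label{th:det}
Let $\la,\mu,\nu\vdash n$ and put $\delta=H(\la)H(\mu)H(\nu)/n^2$. If $\delta\le2^{-48}$, then $g(\la,\mu,\nu)>0$. If $\delta\le 2^{-49}$, then, with an absolute implied constant,
$$g(\la,\mu,\nu)=\frac{f^\la f^\mu f^\nu}{n!}\exp\Big(a_1+a_2-\frac{a_1^2}{2}+O(\delta^3n)\Big).$$
\end{theorem}

In particular, $g>0$ for every triple whose rows and columns have length at most $2^{-17}n^{2/3}$. The error term tends to zero when these lengths are $o(n^{5/9})$.

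We have not optimized the constant $2^{-48}$, but no constant larger than $1$ is possible. Indeed, take $n=k^3+1$ and $\la=\mu=\nu=(k^{k^2},1)$, so that $\delta\to1$. A table with marginals $\la',\mu',\nu'$ would need $k^3+1$ ones in a $k\times k\times k$ box, so $g=0$ by \eqref{eq:gT}.

\subsection{Additional related work}

The closest result is a recent preprint of Slonim \cite{Slo}. It shows that $g\sim f^\la f^\mu f^\nu/n!$ when all three dimensions are at least $\sqrt{n!}\,e^{-A\sqrt n}$ for a fixed $A$. That hypothesis forces $\la_1=O(\sqrt n)$, whereas a uniformly random partition has $\la_1$ of order $\sqrt n\log n$ \cite{EL}. The same preprint obtains the limiting factors $e^{-1/24}$ for three staircases and $e^{-1/3}$ for three squares, and traces them to $3$-cycles. All of these triples lie in the range where the error in Theorem~\ref{th:det} tends to zero.

Luo and Sellke \cite{LS} showed that the tensor square of the staircase contains almost every irreducible representation. Saxl's conjecture, that it contains all of them, is the subject of the recent proof preprint \cite{OAI}. Sellke \cite{Sel} showed that a product of a bounded number of random irreducibles contains every irreducible with high probability. Our use of the semigroup property to cut up a random diagram follows \cite{LS,Sel}.

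The zeros of the Wronskians that we study were bounded in the Hermite case by Grosu and Grosu \cite{GG}. A related zero-free problem for the HCIZ integral is treated by Novak \cite{Nov}. Extracting asymptotics from a zero-free disc is Barvinok's interpolation method \cite{Bar}. On the hypergraph side, realizability is NP-complete \cite{DLMO}, and sufficient conditions in terms of the maximum degree appear in \cite{Beh}.

\subsection{Structure of the proof}

The character sum for $g$ can have severe cancellation, so we do not estimate its terms. We view it as one value of a polynomial in the power sums $p_k$ and locate the zeros of that polynomial.

In Section~\ref{sec:schur} we show that $s_\la$ does not vanish when $p_1=1$ and $|p_k|\le(c/H(\la))^{k-1}$. We write $s_\la$ as a Wronskian, eliminate one row at a time, and control the elimination by Cauchy's method of majorants. In Section~\ref{sec:product} we show that the Kronecker product multiplies the radii of such regions and gains a factor of order $n$. For three Schur functions the resulting radius is of order $1/\delta$. Once it reaches $1$, the region contains the point at which the polynomial equals $g$.

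The hypothesis of Theorem~\ref{th:det} is not likely enough to give Theorem~\ref{th:main} directly. In Section~\ref{sec:random} we therefore split each diagram into three, so that the long rows and columns of $\la$, $\mu$ and $\nu$ fall into different triples. Section~\ref{sec:hyper} proves Theorem~\ref{th:hyper} by a separate argument.

\section{Preliminaries: symmetric functions and zero-free polynomials}

We follow \cite{Mac} for symmetric functions. A homogeneous symmetric function $F$ of degree $n$ is regarded as a polynomial $F(p_1,\dots,p_n)$ in the power sums. If $\rho$ has $m_k$ parts equal to $k$, put $z_\rho=\prod_k k^{m_k}m_k!$. The Kronecker product is defined by $p_\rho*p_\rho=z_\rho p_\rho$ and $p_\rho*p_\tau=0$ for $\rho\ne\tau$. It satisfies $\langle F,G\rangle=(F*G)(1,\dots,1)$ and
\begin{equation}\label{eq:triple}
s_\la*s_\mu*s_\nu=\frac1{n!}\sum_{\sigma\in S_n}\chi^\la(\sigma)\chi^\mu(\sigma)\chi^\nu(\sigma)\,p_{\mathrm{type}(\sigma)}.
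\end{equation}

\begin{definition}
For $r>0$, we call $F$ \emph{$r$-zero-free} if $F(1,p_2,\dots,p_n)\ne0$ for all complex $p_2,\dots,p_n$ with $|p_k|\le r^{k-1}$.
\end{definition}

We will use the semigroup property \cite{CHM}. Partitions are added row by row, which amounts to pooling their columns.

\begin{fact}\label{fact:semi}
If $g(\la,\mu,\nu)>0$ and $g(\tilde\la,\tilde\mu,\tilde\nu)>0$, then $g(\la+\tilde\la,\mu+\tilde\mu,\nu+\tilde\nu)>0$.
\end{fact}

The next lemma is the multivariate Schur--Szeg\H{o} composition theorem; see \cite{Hin,BB}. We recall its proof.

\begin{lemma}\label{lem:comp}
Let $P=\sum_m b_mz^m$ and $Q=\sum_m c_mz^m$ be polynomials of degree at most $n$ in each variable $z_k$. Suppose that $P$ has no zero with all $|z_k|\le r_k$, and that $Q$ has no zero with all $|z_k|\le r_k'$. Then
$$\sum_m b_mc_m\prod_k\binom n{m_k}^{-1}z_k^{m_k}$$
has no zero with all $|z_k|\le r_kr_k'$.
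\end{lemma}
\begin{proof}
Rescale so that all radii are $1$. Replace each $z_k^j$ by $e_j(z_{k1},\dots,z_{kn})/\binom nj$. The Grace--Walsh--Szeg\H{o} theorem says that every value of a symmetric multi-affine polynomial on a power of a disc is attained on the diagonal. Hence the two new polynomials have no zeros in the closed unit polydisc. Multiply them, using disjoint sets of variables.

If $A+Bx+Cy+Dxy$ has no zero in the closed unit bidisc, then $|D|<|A|$, as one sees by putting $x=y$. So $A+Dz$ has no zero in the closed unit disc. Apply this operation, Asano's contraction, to each pair of corresponding variables. The result is the coefficientwise product of the two multi-affine polynomials, and it has no zeros in the closed unit polydisc. Finally, set $z_{k1}=\dots=z_{kn}=z_k$.
\end{proof}

We will compose with two particular polynomials.

\begin{lemma}\label{lem:aux}
The polynomial $\Lambda(z)=\sum_{j=0}^n\binom nj^2j!\,(z/n)^j$ has no zero with $|z|\le1/4$. The polynomial $E(z)=\sum_{j=0}^n(nz)^j/j!$ has no zero with $|z|\le1/8$.
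\end{lemma}
\begin{proof}
We have $\Lambda(z)=n!\,(z/n)^nL_n(-n/z)$, where $L_n$ is the Laguerre polynomial. The zeros of $L_n$ are the eigenvalues of the symmetric tridiagonal matrix with diagonal $1,3,\dots,2n-1$ and off-diagonal $1,\dots,n-1$. Its row sums are less than $4n$, which proves the first claim. For $|z|\le1/8$ we have
$$|e^{nz}-E(z)|\le\sum_{j>n}(e/8)^j<e^{-n/8}\le|e^{nz}|,$$
which proves the second.
\end{proof}

\section{Locating the zeros of a Schur function}\label{sec:schur}

This section is devoted to the following estimate.

\begin{proposition}\label{prop:schur}
For every nonempty partition $\la$, the Schur function $s_\la$ is $2^{-10}/H(\la)$-zero-free.
\end{proposition}

Throughout the section, $N=\ell(\la)$, $L=H(\la)\ge N$ and $r=2^{-10}/L$. We fix complex numbers $p_k$ with $|p_k|\le r^{k-1}$ for $k\ge2$, and treat $p_1=x$ as a variable. We write $y=1/x$ and $D=y\,\partial_y=-x\,\partial_x$.

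\subsection{Eliminating one row at a time}

Define polynomials $\phi_l(x)$, the specializations of $h_l$, by
$$\sum_{l\ge0}\phi_l(x)z^l=\exp\Big(xz+\sum_{k\ge2}p_kz^k/k\Big),$$
and put $\phi_l=0$ for $l<0$. Then $\phi_l$ has degree $l$ and $\partial_x\phi_l=\phi_{l-1}$. The numbers $l_j=\la_{N+1-j}+j-1$, for $1\le j\le N$, are distinct elements of $I_0=\{0,\dots,L\}$. The Jacobi--Trudi identity expresses $s_\la$ as a Wronskian in $x$ (compare \cite{BHSS}):
$$s_\la=\Wr(\phi_{l_1},\dots,\phi_{l_N}).$$
For $0\le j<N$ and $l\in I_j=I_0\setminus\{l_1,\dots,l_j\}$, set
$$\psi_j(l)=\frac{\Wr(\phi_{l_1},\dots,\phi_{l_j},\phi_l)}{\Wr(\phi_{l_1},\dots,\phi_{l_j})},\qquad u_j(l)=\frac{x\,\partial_x\psi_j(l)}{\psi_j(l)}-(l-j),$$
where the empty Wronskian is $1$. The $\phi_l$ have distinct degrees, so $\psi_j(l)$ is a nonzero rational function of degree $l-j$. Hence $u_j(l)$ is a rational function of $y$ that vanishes at $y=0$, and we identify it with its Taylor series. Since $s_\la=\prod_{j=1}^N\psi_{j-1}(l_j)$, we have
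\begin{equation}\label{eq:logder}
\frac{x\,\partial_xs_\la}{s_\la}=|\la|+\sum_{j=1}^Nu_{j-1}(l_j).
\end{equation}
It therefore suffices to show that these series have radius of convergence greater than $1$.

\begin{lemma}\label{lem:rec}
For $1\le j<N$ and $l\in I_j$,
$$u_j(l)=u_{j-1}(l)-\frac{Dv_j(l)}{1+v_j(l)},\qquad\text{where}\quad v_j(l)=\frac{u_{j-1}(l)-u_{j-1}(l_j)}{l-l_j}.$$
\end{lemma}
\begin{proof}
Jacobi's identity for Wronskians, as used by Crum \cite{Crum}, gives
$$\psi_j(l)=\psi_{j-1}(l)\left(\frac{\partial_x\psi_{j-1}(l)}{\psi_{j-1}(l)}-\frac{\partial_x\psi_{j-1}(l_j)}{\psi_{j-1}(l_j)}\right)=\psi_{j-1}(l)\,y\,(l-l_j)\big(1+v_j(l)\big).$$
Apply $x\,\partial_x\log$ to both sides.
\end{proof}

\subsection{A norm built from divided differences}

The recursion takes a divided difference in $l$, so we choose a norm that shrinks under this operation. For $I\subseteq I_0$ and $\xi:I\to\mathbb C$, define
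$$\|\xi\|=\sum_{m=0}^{|I|-1}L^m\max\big|\xi[i_0,\dots,i_m]\big|.$$
Here $\xi[i_0,\dots,i_m]$ is the divided difference, and the maximum is over distinct nodes in $I$. Restricting the domain does not increase the norm. On $I_0$, the function $l\mapsto l$ has norm $2L$.

\begin{lemma}\label{lem:norm}
The norm has the following properties.
\begin{enumerate}
\item[(i)] $\|\xi\eta\|\le\|\xi\|\,\|\eta\|$.
\item[(ii)] For $i\in I$, the function $l\mapsto\xi[i,l]$ on $I\setminus\{i\}$ has norm at most $\|\xi\|/L$.
\item[(iii)] If $I=I_0$ and $\xi(0)=0$, then $l\mapsto\xi(l)\eta(l-1)$, taken to be $0$ at $l=0$, has norm at most $\|\xi\|\,\|\eta\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from the Leibniz rule $(\xi\eta)[i_0,\dots,i_m]=\sum_{t=0}^m\xi[i_0,\dots,i_t]\,\eta[i_t,\dots,i_m]$. For (ii), the divided differences of the new function are $\xi[i,i_0,\dots,i_m]$. For (iii), use the Leibniz rule with the nodes in increasing order. If $i_0=0$, the term $t=0$ vanishes. So the shifted factor is only needed at positive nodes, where its divided differences are divided differences of $\eta$.
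\end{proof}

If $u=\sum_su^{(s)}y^s$ is a series whose coefficients are functions on $I$, let $\|u\|$ be the series $\sum_s\|u^{(s)}\|y^s$. We write $\ll$ for coefficientwise inequality. Lemma~\ref{lem:norm} then holds for series, with $\ll$ in place of $\le$. Put $V_j=\|u_j\|/L$. This series has nonnegative coefficients and no constant term.

\begin{lemma}\label{lem:init}
We have $V_0(8)\le1/2$.
\end{lemma}
\begin{proof}
Let $P_k(l)=x^k\phi_{l-k}/\phi_l$, which is a power series in $y$. Then $P_1(l)=l+u_0(l)$, $P_1(0)=0$ and $P_{k+1}(l)=P_1(l)P_k(l-1)$. Lemma~\ref{lem:norm}(iii) gives $\|P_k\|\ll L^k(2+V_0)^k$. Newton's identity $l\phi_l=\sum_{k\ge1}p_k\phi_{l-k}$ reads $u_0=-\sum_{k\ge2}p_ky^kP_k$. Therefore
$$V_0\ll\sum_{k\ge2}2^{-10(k-1)}y^k(2+V_0)^k.$$
Suppose that the truncation of $V_0$ at degree $s$ is at most $1/2$ at $y=8$. Then the truncation at degree $s+1$ is at most $\sum_{k\ge2}2^{-10(k-1)}20^k=400/1004<1/2$ there. The lemma follows by induction on $s$.
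\end{proof}

\subsection{Proof of Proposition~\ref{prop:schur}}

\begin{proof}
Lemma~\ref{lem:norm}(ii) gives $\|v_j\|\ll V_{j-1}$. By Lemmas \ref{lem:rec} and \ref{lem:norm}(i),
\begin{equation}\label{eq:euler}
V_j\ll V_{j-1}+\frac1L\cdot\frac{DV_{j-1}}{1-V_{j-1}}.
\end{equation}
We compare this recursion with a transport equation. Let $U(t,y)$ be the unique formal series in $y$, without constant term, such that
\begin{equation}\label{eq:U}
U=V_0\big(y\,e^{t/(1-U)}\big).
\end{equation}
Its coefficients are polynomials in $t$ and $e^t$ with nonnegative coefficients. In particular, they are nondecreasing and convex for $t\ge0$. Also $U(0,y)=V_0(y)$.

Write $Y=ye^{t/(1-U)}$ and $R=YV_0'(Y)$. Differentiating \eqref{eq:U} gives
$$\Big(1-\frac{tR}{(1-U)^2}\Big)\partial_tU=\frac{R}{1-U},\qquad\Big(1-\frac{tR}{(1-U)^2}\Big)DU=R.$$
Hence $\partial_tU=DU/(1-U)$, and convexity yields
$$U(t,y)+\frac1L\cdot\frac{DU(t,y)}{1-U(t,y)}\ll U(t+1/L,y).$$
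Combining this with \eqref{eq:euler}, we obtain by induction that $V_j\ll U(j/L,y)\ll U(1,y)$ for all $j<N\le L$.

Let $y_0=8e^{-2}>1$. Suppose that the truncation of $U(1,y)$ at degree $s$ is at most $1/2$ at $y_0$. By \eqref{eq:U} and Lemma~\ref{lem:init}, the next truncation is at most $V_0(y_0e^2)=V_0(8)\le1/2$ there. So $U(1,y_0)\le1/2$, and every series in \eqref{eq:logder} has radius of convergence at least $y_0$. The rational function \eqref{eq:logder} thus has no pole at $x=1$, which means that $s_\la(1,p_2,p_3,\dots)\ne0$.
\end{proof}

\section{Passing to Kronecker products}\label{sec:product}

We next show that zero-free regions survive the Kronecker product. The factor $n$ in the conclusion is what allows three small radii to combine into a large one.

\begin{proposition}\label{prop:product}
Let $F$ and $G$ be homogeneous of degree $n$. If $F$ is $r$-zero-free and $G$ is $r'$-zero-free, then $F*G$ is $2^{-9}nrr'$-zero-free.
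\end{proposition}
\begin{proof}
Write $F(1,p_2,\dots,p_n)=\sum_mb_mp^m$ and $G(1,p_2,\dots,p_n)=\sum_mc_mp^m$. The sums are over $m=(m_2,\dots,m_n)$ with $\omega(m):=\sum_kkm_k\le n$. Then
\begin{equation}\label{eq:FG}
(F*G)(1,p_2,\dots,p_n)=\sum_mb_mc_m\,(n-\omega(m))!\prod_{k\ge2}m_k!\,(kp_k)^{m_k}.
\end{equation}
We build this polynomial by three applications of Lemma~\ref{lem:comp}.

First compose $F$ with $G$. Then compose the result with $\prod_{k=2}^n\Lambda(z_k)$, which multiplies the coefficient of $z^m$ by $\prod_k\binom n{m_k}m_k!\,n^{-m_k}$. By Lemma~\ref{lem:aux},
$$Q(z)=\sum_mb_mc_m\prod_{k\ge2}m_k!\,(z_k/n)^{m_k}$$
has no zero with all $|z_k|\le(rr')^{k-1}/4$.

Now fix $z$ with $|z_k|\le8^{-k}(rr')^{k-1}/4$. The polynomial $t\mapsto Q(t^2z_2,\dots,t^nz_n)$ has degree at most $n$ and no zero with $|t|\le8$. Composing it with $E(t)$ multiplies the coefficient of $t^j$ by $n^j(n-j)!/n!$. The result has no zero with $|t|\le1$. At $t=1$ we get
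$$\frac1{n!}\sum_mb_mc_m\,(n-\omega(m))!\prod_{k\ge2}m_k!\,(n^{k-1}z_k)^{m_k}\ne0.$$
So \eqref{eq:FG} is nonzero whenever $|p_k|\le(nrr')^{k-1}/(4k\cdot8^k)$ for all $k$. To finish, note that $4k\cdot8^k\le2^{9(k-1)}$ for $k\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:det}]
By Propositions \ref{prop:schur} and \ref{prop:product}, the function $s_\la*s_\mu*s_\nu$ is $r$-zero-free for $r=2^{-48}/\delta$. Substitute $p_k=t^{k-1}$ in \eqref{eq:triple}. It follows that
$$A(t)=\sum_{j=0}^{n-1}a_jt^j$$
has no zero with $|t|\le r$. We have $A(0)=1$ and $A(1)=n!\,g(\la,\mu,\nu)/(f^\la f^\mu f^\nu)$. If $r\ge1$, the nonnegative integer $g(\la,\mu,\nu)$ is therefore nonzero.

Suppose that $r\ge2$. Write $A(t)=\prod_i(1-t/t_i)$, with fewer than $n$ roots $t_i$. The coefficient of $t^j$ in $\log A(t)$ is $-\sum_it_i^{-j}/j$, which has modulus at most $nr^{-j}/j$. The coefficients of $t$ and $t^2$ are $a_1$ and $a_2-a_1^2/2$. At $t=1$ the remaining terms contribute at most $nr^{-3}=O(\delta^3n)$.
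\end{proof}

\section{Random partitions and the proofs of Theorems \ref{th:main} and \ref{th:value}}\label{sec:random}

Write $\P_n$ for the uniform measure on partitions of $n$, and $m_k$ for the number of parts equal to $k$. Let $\beta=\pi/\sqrt{6n}$, and let $Z_1,Z_2,\dots$ be independent geometric variables with $\P(Z_k\ge j)=e^{-\beta kj}$ for $j=0,1,\dots$. Fristedt \cite{Fri} showed that the event $\sum_kkZ_k=n$ has probability $\Theta(n^{-3/4})$, and that conditioned on it $(Z_k)$ has the law of $(m_k)$. So probability bounds transfer from $(Z_k)$ to $(m_k)$ at the cost of a factor $O(n^{3/4})$.

A union bound and conjugation give
\begin{equation}\label{eq:tail}
\P_n(H(\la)>2x)=O(n^{5/4}e^{-\beta x}).
\end{equation}
We also have $\P(kZ_k\ge x)\le e^{-\beta x}$. Bernstein's inequality for sub-exponential variables \cite[Section~2.8]{Ver} thus gives an absolute $c_0>0$ such that, for weights $|w_k|\le1$ and $0<x\le M\sqrt n$,
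\begin{equation}\label{eq:bern}
\P_n\Big(\Big|\sum_{k\le M}w_kk\,(m_k-\E Z_k)\Big|\ge x\Big)=O\big(n^{3/4}e^{-c_0x^2/(Mn)}\big).
\end{equation}

\subsection{Separating the long rows and columns}

Given a constant $B$, put $K=\lfloor\sqrt n/B\rfloor$. Call a part \emph{moderate} if its size lies in $[K,B\sqrt n]$.

\begin{lemma}\label{lem:split}
There is a constant $B$ such that the following holds with $\P_n$-probability $1-e^{-\Omega(\sqrt n)}$. For any integers $n_1,n_2\in[n/4,2n/5]$, there are two disjoint collections of moderate parts with sums exactly $n_1$ and $n_2$.
\end{lemma}
\begin{proof}
We have $\int_0^\infty x(e^{\pi x/\sqrt6}-1)^{-1}dx=1$. Choose $B\ge1000$ so that the integral over $[1/B,B]$ exceeds $0.95$. By \eqref{eq:bern}, the moderate parts have total size at least $0.9n$ with the required probability.

Take $\lfloor K/2\rfloor$ disjoint pairs $\{j,j+1\}$ in $[K,2K]$. The events $\{Z_j\ge15,\ Z_{j+1}\ge15\}$ are independent, and each has probability at least $e^{-60\beta K}>0.9$. By Chernoff's bound, at least $K/3$ of them occur with probability $1-e^{-\Omega(\sqrt n)}$. Call two parts of sizes $j$ and $j+1$ in $[K,2K]$ a \emph{switch}. With the required probability, $\la$ then contains $5K$ disjoint switches. Their total size is at most $20K^2\le n/100$, so the other moderate parts have total size at least $0.89n$.

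For $i=1,2$, reserve $2K$ switches and start the $i$th collection with the smaller part of each. Add unused moderate parts from outside the switches until the shortfall from $n_i$ lies in $[0,B\sqrt n)$. There are enough of them, since $n_1+n_2\le0.8n$. Next add $O(B^2)$ parts from the $K$ unreserved switches until the shortfall lies in $[0,2K)$. Finally, exchange the smaller part for the larger one in as many reserved switches as are needed to reach $n_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
The probability in question is positive for each $n$, so we may assume that $n$ is large. Take $B$ from Lemma~\ref{lem:split} and set $\eps=2^{-57}B^{-2}$. With probability $1-e^{-\Omega(\sqrt n)}$, the conclusion of that lemma holds for $\la',\mu',\nu'$, and by \eqref{eq:tail} each of $H(\la),H(\mu),H(\nu)$ is at most $2\eps n$. Assume that this happens.

Write $n=n_1+n_2+n_3$ with $|n_i-n/3|<1$. By distributing columns, we can write
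$$\la=\la^{(1)}+\la^{(2)}+\la^{(3)},\qquad\mu=\mu^{(1)}+\mu^{(2)}+\mu^{(3)},\qquad\nu=\nu^{(1)}+\nu^{(2)}+\nu^{(3)},$$
where $\la^{(i)},\mu^{(i)},\nu^{(i)}\vdash n_i$, and every piece other than $\la^{(1)},\mu^{(2)},\nu^{(3)}$ has only moderate columns. A piece with only moderate columns has largest hook at most $B\sqrt n+n/K\le3B\sqrt n$. The three exceptional pieces have largest hook at most $2\eps n$, and each triple $(\la^{(i)},\mu^{(i)},\nu^{(i)})$ contains exactly one of them. Each triple therefore has
$$\delta\le\frac{2\eps n\cdot9B^2n}{(n/4)^2}\le2^{-48}.$$
Theorem~\ref{th:det} shows that all three Kronecker coefficients are positive, and Fact~\ref{fact:semi} gives $g(\la,\mu,\nu)>0$.
\end{proof}

\subsection{The typical value}

To evaluate $a_1$ and $a_2$ we need the content sums $C_d=\sum_{(i,j)\in\la}(j-i)^d$.

\begin{lemma}\label{lem:contents}
With $\P_n$-probability $1-o(1)$ we have $H(\la)=O(\sqrt n\log^2n)$, $C_1=O(n^{1.3})$ and $C_2=(7/5+o(1))n^2$.
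\end{lemma}
\begin{proof}
Let $M=\lceil\sqrt n\log^2n\rceil$. By \eqref{eq:tail}, we may assume that $H(\la)\le M$. Apply \eqref{eq:bern} with $x=n^{0.78}$ to the weights $k/M$, $(k/M)^2$, and $(j/k)\mathbf 1_{k\ge j}$ for each $j\le M$. We may assume that all these estimates hold for both $\la$ and $\la'$.

The first choice puts $\sum_i\la_i^2$ and $\sum_j(\la_j')^2$ within $O(n^{1.3})$ of the same number. Their difference is $2C_1$.

Recall that $\E Z_k=(e^{\beta k}-1)^{-1}$, and note that $\zeta(4)\beta^{-4}=2n^2/5$. The second choice gives
$$\sum_i\la_i^3\sim\beta^{-4}\int_0^\infty\frac{u^3\,du}{e^u-1}=6\zeta(4)\beta^{-4}=\frac{12}5n^2,$$
and likewise for $\la'$. The third gives $j\la_j'=j\sum_{k=j}^M\E Z_k+O(n^{0.78})$ for all $j\le M$. Since $j\la_j'\le n$, we deduce that
$$\sum_jj(\la'_j)^2=\sum_{j\le M}j\Big(\sum_{k=j}^M\E Z_k\Big)^2+O(n^{1.78}\log n)\sim\beta^{-4}\int_0^\infty u\log^2(1-e^{-u})\,du=\frac{n^2}5.$$
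The last step uses Euler's sum $\sum_{a,b\ge1}1/(ab(a+b)^2)=\zeta(4)/2$. Finally,
\[C_2=\frac13\sum_i\la_i^3+\frac13\sum_j(\la_j')^3-\sum_jj(\la_j')^2+O(nM)\sim\frac75n^2.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:value}]
Let $\kappa_2$, $\kappa_3$ and $\kappa_{2,2}$ be the scalars by which the class sums of transpositions, $3$-cycles and double transpositions act in the representation $\la$. The classical content formulas are $\kappa_2=C_1$ and $\kappa_3=C_2-\binom n2$. Squaring the sum of all transpositions gives $\kappa_2^2=\binom n2+3\kappa_3+2\kappa_{2,2}$.

The three classes have sizes asymptotic to $n^2/2$, $n^3/3$ and $n^4/8$. By Lemma~\ref{lem:contents}, with high probability the values of $\hchi^\la$ on them are
$$O(n^{-0.7}),\qquad\Big(\frac{27}{10}+o(1)\Big)n^{-1},\qquad O(n^{-1.4}),$$
and the same holds for $\mu$ and $\nu$. Thus $a_1\to0$ and $a_2\to\frac13(27/10)^3=6561/1000$ in probability. With high probability we also have $\delta^3n=O(n^{-1/2}\log^{18}n)$, so Theorem~\ref{th:det} completes the proof.
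\end{proof}

\section{Hypergraphs}\label{sec:hyper}

Call a partition \emph{realizable} if it is the degree sequence of a $3$-uniform hypergraph. There are $\exp((\pi\sqrt2+o(1))\sqrt n)$ partitions of $3n$. To prove Theorem~\ref{th:hyper}, we must show that $\exp((\pi\sqrt{7/5}+o(1))\sqrt n)$ of them are not realizable. We start with the dominance principle used in \cite{CM}, and a consequence of it.

\begin{lemma}\label{lem:dom}
A partition dominated by a realizable partition is realizable. In particular, if $u\ge3$ and $\binom u3\le N<\binom{u+1}3$, then every partition of $3N$ with parts at most $\binom{u-1}2$ is realizable.
\end{lemma}
\begin{proof}
Suppose that $\deg v>\deg v'$, where $v'$ may be isolated. Then some edge containing $v$ but not $v'$ becomes a non-edge when $v$ is replaced by $v'$. Making this replacement transfers one unit of degree from $v$ to $v'$, and such transfers generate the dominance order.

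For the second claim, take all triples on $u$ vertices, together with $N-\binom u3$ triples through one further vertex. The degree sequence has at most $u+1$ parts, of which the first $u$ are at least $\binom{u-1}2$. So it dominates the given partition.
\end{proof}

\subsection{Making room for one large degree}

Deleting a vertex from the edges that contain it leaves a graph, its \emph{link}. Say that a graph \emph{fits under} a partition $\alpha$ if each vertex $i$ has degree at most $\alpha_i$. Define
$$w_{k,l}(\alpha)=kl+2|\alpha|+\sum_{i>k}\alpha_i+\sum_{i>l}\alpha_i,\qquad w(\alpha)=\min\Big\{3|\alpha|,\ \min_{1\le k\le l}w_{k,l}(\alpha)\Big\}.$$

\begin{lemma}\label{lem:link}
If a graph with $m$ edges fits under $\alpha$, then $2m+2|\alpha|\le w(\alpha)$. Conversely, such a graph exists whenever $m\ge0$ and $2m+2|\alpha|\le w(\alpha)-\sqrt{|\alpha|}-1$.
\end{lemma}
\begin{proof}
Clearly $2m\le|\alpha|$. Also, each vertex $i$ has at most $\min(\alpha_i,k)$ neighbors among the first $k$ vertices. So the first $k$ degrees sum to at most $kl+\sum_{i>l}\alpha_i$. Adding the other degrees proves the first claim.

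For the converse, let $d\le\sqrt{|\alpha|}$ be the side of the Durfee square of $\alpha$, and put $\Delta=3|\alpha|-w(\alpha)\ge0$. For $1\le k\le d$ and $l=\alpha_k'\ge k$, the inequality $w(\alpha)\le w_{k,l}(\alpha)$ reads
$$\sum_{i\le k}\alpha_i\le k^2+\sum_{i>k}\min(\alpha_i,k)+\Delta.$$
Append $t$ parts equal to $1$, where $t\in\{\Delta+d,\Delta+d+1\}$ is chosen so that $|\alpha|+t$ is even. The new partition $\gamma$ satisfies
$$\sum_{i\le k}\gamma_i\le k(k-1)+\sum_{i>k}\min(\gamma_i,k)$$
for $k\le d$. For $k>d$ we have $\gamma_k\le k-1$, so each further inequality follows from the preceding one. By the Erd\H{o}s--Gallai theorem \cite{EG}, $\gamma$ is the degree sequence of a graph. Deleting the $t$ appended vertices leaves at least $(|\alpha|-t)/2\ge m$ edges, and we keep $m$ of them.
\end{proof}

\subsection{Counting the obstructions}

\begin{lemma}\label{lem:count}
As $X\to\infty$, we have $\log\#\{\alpha:w(\alpha)\le X\}\sim\pi\sqrt{7X/30}$.
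\end{lemma}
\begin{proof}
Summing over the columns of $\alpha$ gives, for $\eps>0$,
$$G_{k,l}:=\sum_\alpha e^{-\eps w_{k,l}(\alpha)}=e^{-\eps kl}\prod_{j\ge1}\big(1-e^{-\eps(2j+(j-k)_++(j-l)_+)}\big)^{-1}.$$
For $0\le a\le b$, set
\begin{align*}
\Psi(a,b)&=-ab-\int_0^\infty\log\big(1-e^{-2x-(x-a)_+-(x-b)_+}\big)\,dx\\
&=-ab+\frac{\pi^2}{12}-\frac16\Li_2(e^{-2a})-\frac1{12}\Li_2(e^{a-3b}).
\end{align*}
Comparing the sum with the integral shows that $\eps\log G_{k,l}\le\Psi(\eps k,\eps l)$. It also shows that $\eps\log G_{k,l}\to\Psi(a,b)$ when $\eps\to0$ and $(\eps k,\eps l)\to(a,b)$.

We claim that $\max\Psi=7\pi^2/120$. Put $u=e^{-2a}$ and $v=e^{a-3b}$. At a critical point with $0<a<b$ we would have $1-v=u^2$ and $1-u=uv$. These equations force $u^2+u=1$ and $v=u$, that is, $a=b$. So there is no interior critical point. On the edge $a=0$ we have $\Psi\le\pi^2/18$. As $b\to\infty$ we have $\Psi\le\pi^2/18+o(1)$, by treating $a\le b^{-1/2}$ and $a>b^{-1/2}$ separately.

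On the diagonal, $\Psi=-a^2+\pi^2/12-\frac14\Li_2(u)$ is concave in $a$, with its maximum at $u=(\sqrt5-1)/2$. Landen's evaluation $\Li_2(u)=\pi^2/10-\log^2u$ at this point gives $\Psi=7\pi^2/120>\pi^2/18$. This proves the claim.

Now let $S(\eps)=\sum_\alpha e^{-\eps w(\alpha)}$. Then
$$\max_{k,l}G_{k,l}\le S(\eps)\le e^{\pi^2/(18\eps)}+\sum_{1\le k\le l}G_{k,l}.$$
Since $G_{k,l}\le e^{-\eps kl+\pi^2/(12\eps)}$, the terms with $kl>\eps^{-2}$ sum to $o(1)$. There are at most $\eps^{-4}$ other terms. Hence $\log S(\eps)\sim7\pi^2/(120\eps)$.

The Tauberian theorem of Hardy and Ramanujan \cite{HR} says that if $b_j\ge0$ and $\log\sum_jb_je^{-\eps j}\sim\theta/\eps$ as $\eps\to0$, then $\log\sum_{j\le X}b_j\sim2\sqrt{\theta X}$. Taking $\theta=7\pi^2/120$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:hyper}]
For the lower bound, take any $\alpha$ with $w(\alpha)<6n$. Then $m=3n-|\alpha|$ is positive, and we form $\la\vdash3n$ by inserting a part $m$ into $\alpha$. In a realization of $\la$, the link of the vertex corresponding to this part would have $m$ edges and fit under $\alpha$. Lemma~\ref{lem:link} rules this out. Each $\la$ arises from at most $3n$ choices of $\alpha$, so Lemma~\ref{lem:count} gives the lower bound.

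For the upper bound, let $n$ be large and let $\la\vdash3n$ be non-realizable. Let $\alpha$ consist of the parts of $\la$ of size at most $n^{0.6}$, and put $m=3n-|\alpha|$. We claim that $w(\alpha)\le6n+3n^{0.95}$.

Suppose not. Since $w(\alpha)\le3|\alpha|$, we have $n-m>n^{0.95}$. By Lemma~\ref{lem:link}, a graph with $m$ edges fits under $\alpha$. Subtracting its degrees from $\alpha$ leaves a sequence with sum $3(n-m)$ and entries at most $n^{0.6}=o((n-m)^{2/3})$. Lemma~\ref{lem:dom} realizes this sequence. Add one new vertex whose link is the graph. This realizes the partition obtained from $\la$ by merging all parts larger than $n^{0.6}$. That partition dominates $\la$, contradicting Lemma~\ref{lem:dom}.

At most $3n^{0.4}$ parts of $\la$ exceed $n^{0.6}$, so each $\alpha$ arises from $e^{o(\sqrt n)}$ choices of $\la$. The claim and Lemma~\ref{lem:count} now give the upper bound.
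\end{proof}

\subsection{Plethysm}

Realizability of $\la\vdash3n$ says that the monomial with exponents $\la$ occurs in the plethysm $e_n[e_3]$. In analogy with \eqref{eq:gT}, occurrence of $s_\la$ is a stronger property. Our method applies to it as well. By \eqref{eq:tail}, a random partition satisfies the hypothesis below with probability $1-e^{-\Omega(n^{1/6})}$.

\begin{proposition}
If $\la\vdash3n$ and $H(\la)\le2^{-25}n^{2/3}$, then $s_\la$ occurs in both $h_n[h_3]$ and $e_n[e_3]$.
\end{proposition}
\begin{proof}
The two plethysms are exchanged by conjugating all partitions, so it is enough to treat the first. It equals $h_n(q_1,\dots,q_n)$, where $q_k=(p_k^3+3p_kp_{2k}+2p_{3k})/6$.

Let $r=2^{-6}n^{-1/3}$, and suppose that $p_1=1$ and $|p_k|\le r^{k-1}$. Then $|q_1|\ge1/12$ and $|q_k|\le r^{3(k-1)}$. For $k\ge2$ this gives $|q_k/q_1^k|\le(144r^3)^{k-1}\le(2^{-10}/n)^{k-1}$. Proposition~\ref{prop:schur} for $h_n=s_{(n)}$, together with homogeneity, shows that $h_n[h_3]$ is $r$-zero-free. By Propositions \ref{prop:schur} and \ref{prop:product}, $s_\la*h_n[h_3]$ is $1$-zero-free. Hence $\langle s_\la,h_n[h_3]\rangle\ne0$.
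\end{proof}

\end{document}
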